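\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bM}{\mathbf M}
\newcommand{\bF}{\mathbf F}
\newcommand{\ff}{\mathbf f}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\gh}{\mathsf g}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diam}{diam}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title[Sign clusters of the free field in dimension three]{Scaling limit and M\"obius invariance of the sign clusters of the free field in dimension three}
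\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the sign clusters of the Gaussian free field on the metric graph of $\Z^3$, each carrying the absolute value of the field, converge in law in the fine mesh limit. The limit is a countable collection of random measures. Its law is invariant under all M\"obius transformations, and with independent signs the measures add up to the continuum free field. The proof rests on an exact equation, valid on every electrical network, whose error term involves three distinct clusters.
\end{abstract}

\maketitle

\section{Introduction and presentation of results}

\subsection*{Ray-Knight identity and sign clusters}

Lupu, Sabot and Tarr\`es \cite{LST21} invert the second Ray-Knight identity on the line by a self-repelling diffusion, which they obtain as a fine mesh limit. This diffusion lives on a connected component of the non-zero set of a Gaussian free field (GFF). The discrete inversion \cite{LST19} works on every electrical network, where these components become the sign clusters of the GFF on the metric graph \cite{Lup16}.

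On the line the sign clusters are intervals. In the plane their fine mesh limit is known \cite{Lup19,ALS20,ALS23}. The Ray-Knight identity also has a continuum version in dimension three, but there even the existence of a limit for the clusters is a conjecture, due to Werner \cite{Wer21}. We prove this conjecture for the measures carried by the clusters, and we show that the limit is conformally invariant.

Give each edge of $\eps\Z^3$ the conductance $\eps$. Let $G^\eps$ be the Green function, that is the inverse of the operator $u\mapsto\eps\sum_{y\sim x}(u(x)-u(y))$. Then $G^\eps(x,x)\asymp\eps^{-1}$, and $G^\eps(x,y)=(4\pi|x-y|)^{-1}(1+O(\eps^2|x-y|^{-2}))$ for $x\neq y$. Let $\phi$ be the centered Gaussian field with covariance $G^\eps$.

\begin{defn}
Given $\phi$, open each edge $\{x,y\}$ independently with probability
\[1-\exp(-2\eps(\phi_x\phi_y)^+).\]
A \emph{sign cluster} $\cC$ is a connected component for the open edges. We set
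\[
\mu_\cC=\eps^3\sum_{x\in\cC}|\phi_x|\,\delta_x,\qquad \bM^\eps=(\mu_\cC)_\cC .
\]
\end{defn}

An edge is open exactly when the metric graph extension of $\phi$ has no zero on it. Given $|\phi|$ and the open edges, the signs of the clusters are independent and uniform \cite{Lup16}. The model is critical, and we will use the following bound on its one-arm probability.

\begin{thm}[Drewitz-Pr\'evost-Rodriguez \cite{DPR25}, Cai-Ding \cite{CD24}]
\label{ThmArm}
The probability that the cluster of the origin has diameter at least $\rho$ is $O((\eps/\rho)^{1/2})$. In particular all clusters are finite.
\end{thm}

\subsection*{Statement of the results}

Let $\chi(x)=(1+|x|)^{-3}$. Let $\mathcal M$ be the space of non-zero measures $\mu$ on $\R^3$ with $\mu(\chi)<\infty$, with the topology of weak convergence of $\chi\mu$. We see $\bM^\eps$ as a point process on $\mathcal M$. Convergence in law means that $\sum_\cC\Upsilon(\mu_\cC)$ converges in law for every bounded continuous $\Upsilon$ which vanishes when $\mu(\chi)$ is small enough.

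\begin{thm}
\label{ThmConv}
As $\eps\to0$, $\bM^\eps$ converges in law to a collection $\bM=(\mu_j)_j$ of non-atomic measures with compact supports. If $(\sigma_j)$ are independent uniform signs, then $\sum_j\sigma_j\mu_j(g)$ converges in $L^2$ for every $g\in C_c(\R^3)$. This sum defines the GFF on $\R^3$, with covariance $(4\pi|x-y|)^{-1}$.
\end{thm}

For a M\"obius transformation $\Gamma$, let $|\Gamma'|$ denote its local dilation factor. For a measure $\mu$ and a function $F$, set
\[
\mu^\Gamma=\Gamma_*(|\Gamma'|^{5/2}\mu),\qquad F^\Gamma\circ\Gamma=|\Gamma'|^{-5/2}F,
\]
so that $\mu^\Gamma(F^\Gamma)=\mu(F)$.

\begin{thm}
\label{ThmInv}
For every M\"obius transformation $\Gamma$ of $\R^3\cup\{\infty\}$, the collection $(\mu_j^\Gamma)_j$ has the same law as $(\mu_j)_j$.
\end{thm}

All the moments of $\bM^\eps$ converge as well (Lemma \ref{LemMoments}). The simplest one that is not a correlation function of the GFF takes the form predicted by conformal field theory.

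\begin{cor}
\label{CorThree}
There is $c_3\in(0,\infty)$ such that, for every $g\in C_c((\R^3)^3)$,
\[
\lim_{\eps\to0}\eps^9\sum_{x,y,z}g(x,y,z)\,
\E\big[|\phi_x\phi_y\phi_z|\,\1_{x,y,z\text{ in the same cluster}}\big]
=c_3\int\frac{g(x,y,z)\,dx\,dy\,dz}{\sqrt{|x-y|\,|y-z|\,|z-x|}} .
\]
\end{cor}

Our results concern the measures. We do not prove the convergence of the clusters in the Hausdorff distance. We also do not treat dimensions $4$ and $5$, which are part of Werner's conjecture, because Lemma \ref{LemHit} fails there.

\subsection*{Heuristic reduction to three clusters}

The following explanation is not used in the proofs. Place several sources in the network, and consider the probability that no two of them are connected. With two sources this probability is an explicit function of the Green function. So a local change of the network that preserves the Green function at large distances should matter only when the clusters of three different sources come near the place of the change.

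Fix one of these three clusters. The other two reach it along random walk paths. Summing over the end point of the first path costs nothing, since harmonic measure has bounded mass. The second path has to reach the same place while avoiding the first one, and in dimension three this costs a positive power of $\eps$. Thus one should be able to modify the network everywhere, at a total cost $\eps^\alpha$. We use this freedom to replace the lattice by a spread-out network, which no longer remembers the mesh or the orientation of the lattice.

\subsection*{Other works on sign clusters}

Critical exponents for this model were obtained by Ding and Wirth \cite{DW20}, by Drewitz, Pr\'evost and Rodriguez \cite{DPR23,DPR25}, and by Cai and Ding \cite{CD24,CD25a}. These works give orders of magnitude. Cai and Ding \cite{CD25b} also showed that in dimension three the clusters have a larger dimension than those of the continuum Brownian loop soup, which are studied by Jego and Lupu \cite{JL26}. So the loop soup does not directly provide the limit. The planar analogue of Theorem \ref{ThmConv} is the excursion decomposition of Aru, Lupu and Sep\'ulveda \cite{ALS23}. To our knowledge, no scaling limit had been obtained for these clusters in dimension three.

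We borrow several ideas. The random cluster weights of Section \ref{SecNetwork} are those of \cite{Lup16,LW16}. Lupu and Werner \cite{LW18} proved that the connection probability of two boundary sets is invariant under electrical equivalence, and noted that this invariance does not extend to three points. Our Proposition \ref{PropEq} measures the defect. The plan of comparing two lattices with a power law error, and deducing both convergence and invariance, is that of Kozma \cite{Koz07} for the loop-erased random walk. Lemma \ref{LemHit} is a variant of known hitting estimates for random walk paths \cite{Koz07,SS18}.

\subsection*{Organization of the article}

In Section \ref{SecNetwork} we introduce the separation of sources and prove the exact equation. In Section \ref{SecStab} we deduce stability estimates that hold on all networks. In Section \ref{SecSpread} we replace the lattice by a spread-out network, and in Section \ref{SecCompare} we compare two such networks. In Section \ref{SecLimit} we prove the results stated above. Standard estimates on simple random walk are taken from \cite{LL10}.

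\section{Separation of sources on a finite network}
\label{SecNetwork}

A \emph{network} is a finite set $V$ with a symmetric positive definite matrix $L$, whose off-diagonal entries $-C_{xy}$ are non-positive and whose row sums are non-negative. We denote the row sums by $C_{x\partial}$, where $\partial$ is a cemetery point. Then
\[
\cE(u):=\langle u,Lu\rangle=\sum_{\{x,y\}\subset V\cup\{\partial\}}C_{xy}(u(x)-u(y))^2,\qquad u(\partial)=0 .
\]
Let $G=L^{-1}$. For $W\subset V$, let $G_W$ be the inverse of the restriction $L|_W$, extended by $0$. These matrices have non-negative entries and increase with $W$. If $u=0$ outside $W$ and $Lu\le f$ on $W$, then $u\le G_Wf$.

Let $\phi$ be centered Gaussian with covariance $G$. Define the clusters by opening each edge $\{x,y\}\subset V$ with probability $1-\exp(-2C_{xy}(\phi_x\phi_y)^+)$, and set $m_\cC(f)=\sum_{x\in\cC}f(x)|\phi_x|$. A family of \emph{sources} is a family $\ff=(f_1,\dots,f_k)$ of non-negative functions on $V$. We always write
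\[
f=\textstyle\sum_if_i,\qquad h_i=Gf_i,\qquad h=Gf,\qquad H=\langle f,h\rangle .
\]
Our observable is
\begin{equation}
\label{EqZ}
Z(L,\ff)=\E\prod_\cC\Theta\big(m_\cC(f_1),\dots,m_\cC(f_k)\big),\qquad
\Theta(m)=e^{-\sum_im_i}\Big(1+\frac12\sum_i(e^{2m_i}-1)\Big).
\end{equation}
For $m\ge0$ we have $0<\Theta(m)\le\cosh(\sum_im_i)$, and $\E\prod_\cC\cosh m_\cC(f)=\E e^{\langle f,\phi\rangle}=e^{H/2}$. So $Z\le e^{H/2}$, and the product in \eqref{EqZ} has second moment at most $e^{2H}$. Hence $Z$ passes to the limit when the masses of the clusters converge in law and $H$ stays bounded. The change of variables $\phi\mapsto\phi/\lambda$ also shows that, for a positive diagonal matrix $\lambda$,
\begin{equation}
\label{EqGauge}
Z(L,\ff)=Z(\lambda L\lambda,\lambda\ff).
\end{equation}

To interpret $Z$, add \emph{ghost} vertices $\gh_1,\dots,\gh_k$, with $C_{x\gh_i}=f_i(x)$ and no edges between ghosts. For $r\in(0,\infty)^V$, extended by $r_{\gh_i}=1$, and for a set $\omega$ of open edges, consider the weight
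\begin{equation}
\label{EqWeight}
\frac{\sqrt{\det L}}{(2\pi)^{|V|/2}}\;e^{-\frac12\sum_xL_{xx}r_x^2}\;2^{n(\omega)}
\prod_{\{a,b\}}e^{-C_{ab}r_ar_b}\prod_{\{a,b\}\in\omega}(e^{2C_{ab}r_ar_b}-1).
\end{equation}
Here $n(\omega)$ counts the \emph{free} components, namely those containing no ghost. The cemetery plays no role in this formula.

Without ghosts, \eqref{EqWeight} is the density of $(|\phi|,\omega)$. Summing over the ghost edges of each cluster shows that the total weight is $e^{H/2}$, and that $Z$ is the weight of the event that no two ghosts are connected. Let $\bP$ be the normalized restriction of \eqref{EqWeight} to this event, with expectation $\bE$. Let $A_i\subset V$ be the set of vertices connected to $\gh_i$, and put $\psi_i(x)=r_x\1_{x\in A_i}$.

Under the unrestricted weight, give independent uniform signs to the free components and the sign $+$ to the others. The resulting field is Gaussian with mean $h$ and covariance $G$. So the probability that $z$ is connected to a ghost is the mean of the sign at $z$, and therefore
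\begin{equation}
\label{EqOnePoint}
Z\,\bP(z\in A_i)\le e^{H/2}\,h(z)\,G(z,z)^{-1/2}.
\end{equation}

Set $\eta_{ab}=1$ if $a$ and $b$ are connected, $\eta_{ab}=-1$ if they are connected to two different ghosts, and $\eta_{ab}=0$ otherwise. For $x,y\in V$, define
\[
K(x,y)=\bE[r_xr_y\eta_{xy}]-G(x,y),\qquad
U_i(y)=\bE[r_y\eta_{y\gh_i}]=\bE\Big[\psi_i(y)-\sum_{j\ne i}\psi_j(y)\Big].
\]

\begin{lemma}
\label{LemVar}
Along a smooth path of networks and sources,
\[
\frac d{dt}\log Z=-\frac12\Tr(\dot LK)+\sum_i\langle\dot f_i,U_i\rangle .
\]
\end{lemma}

\begin{proof}
Fix $r$ and all the edges except $\{a,b\}$, and let $J=C_{ab}r_ar_b$. Sum over the allowed states of this edge. The result is proportional to $e^J$ if $a$ and $b$ are already connected, to $e^{-J}$ if they are connected to different ghosts, and to $\cosh J$ otherwise. In the last case the open state contributes $\sinh J$. So in all cases differentiating in $C_{ab}$ inserts $r_ar_b\eta_{ab}$. Differentiating the diagonal terms inserts $-\frac12\dot L_{xx}r_x^2$, and the determinant gives $\frac12\Tr(\dot LG)$.
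\end{proof}

For $i\ne l$, the contact between $A_i$ and $A_l$ is measured by
\[
\mm_{il}(z)=\1_{z\in A_i}\Big(f_l(z)+\sum_{a\in V\setminus\{z\}}C_{za}\psi_l(a)\Big).
\]
We set
\[
M(z,y)=2\sum_{i,l,j\text{ distinct}}\bE[\mm_{il}(z)\psi_j(y)].
\]
Note that $M\ge0$ and $M(z,z)=0$. The next identity is the basis of the article.

\begin{prop}
\label{PropEq}
For all $z,y\in V$,
\[
(LK)(z,y)=\sum_if_i(z)U_i(y)+M(z,y).
\]
\end{prop}

\begin{proof}
Let $\mathcal Y=L_{zz}r_z\eta_{zy}-\sum_{a\ne z}C_{za}r_a\eta_{ay}$, where the sum includes the ghosts. We have to show that $\bE[r_y\mathcal Y]=\1_{y=z}+M(z,y)$.

Condition on $(r_a)_{a\ne z}$ and on the edges not adjacent to $z$. These edges split the other vertices into components. For a component $B$ put $w_B=\sum_{a\in B}C_{za}r_a$. Write $w_i$ for the component of $\gh_i$, and $w=\sum_iw_i$.

Given $r_z=t$, the following choices are independent. A free component $B$ is joined to $z$ with weight $2\sinh(tw_B)$, and is not joined with weight $2e^{-tw_B}$. The vertex $z$ is joined to the component of $\gh_i$ with weight $E_i=e^{-tw}(e^{2tw_i}-1)$, and to no ghost component with weight $2e^{-tw}$. Put
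\[
\Pi=\prod_{B\text{ free}}2\cosh(tw_B),\qquad \Phi=2e^{-tw}+\sum_iE_i,\qquad \Phi_j=E_j-\sum_{i\ne j}E_i .
\]
The conditional density of $t$ is proportional to $\gamma\Pi\Phi$, where $\gamma=e^{-L_{zz}t^2/2}$. From $E_i'=(2w_i-w)E_i+2w_ie^{-tw}$ we get
\begin{equation}
\label{EqPhi}
\Phi'=\sum_jw_j\Phi_j,\qquad \Phi_j'-(2w_j-w)\Phi=2\sum_{i\ne j}\ \sum_{l\ne i,j}E_iw_l .
\end{equation}
We will also use that $\int_0^\infty L_{zz}t\gamma F\,dt=\int_0^\infty\gamma F'\,dt$ when $F(0)=0$. There are three cases.

Suppose that $y$ is in the component of $\gh_j$. The unnormalized conditional mean of $\mathcal Y$ is
\[
\int_0^\infty\gamma\big(L_{zz}t\,\Pi\Phi_j-\Pi'\Phi_j-(2w_j-w)\Pi\Phi\big)dt
=2\sum_{i\ne j}\ \sum_{l\ne i,j}\int_0^\infty\gamma\,\Pi E_iw_l\,dt,
\]
because $\Phi_j(0)=0$. The last integral is the unnormalized conditional mean of $\mm_{il}(z)$.

Suppose that $y$ is in a free component $B$, and let $\Pi_B=\Pi\tanh(tw_B)$. The unnormalized conditional mean of $\mathcal Y$ is
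\[
\int_0^\infty\gamma\Big(L_{zz}t\,\Pi_B\Phi-\Pi_B'\Phi-\Pi_B\sum_jw_j\Phi_j\Big)dt=0,
\]
by \eqref{EqPhi} and $\Pi_B(0)=0$. In this case $\mm_{il}(z)\psi_j(y)=0$ for distinct $i,l,j$, since $y$ can reach a ghost only through $z$.

Finally, if $y=z$, the unnormalized conditional mean of $r_z\mathcal Y$ is
\[
\int_0^\infty\gamma\,t\big(L_{zz}t\,\Pi\Phi-\Pi'\Phi-\Pi\Phi'\big)dt=\int_0^\infty\gamma\,\Pi\Phi\,dt.
\qedhere
\]
\end{proof}

We will bound $M$ with a discrete form of the strong Markov property of the metric graph GFF.

\begin{lemma}
\label{LemExplore}
Fix $j$ and $S\subset V$. Let $\mathcal A$ be the union of the sets $A_i$, $i\ne j$, and of the clusters that meet $S$. Let $\mathcal F_{j,S}$ be generated by $\mathcal A$, by $r|_{\mathcal A}$ and by the edges with an end in $\mathcal A$. The event $\{A_j\cap S=\emptyset\}$ belongs to $\mathcal F_{j,S}$. On this event, $u=\bE[\psi_j\mid\mathcal F_{j,S}]$ vanishes on $\mathcal A$ and satisfies $Lu\le f_j$ on $V$. In particular $0\le u\le G_{V\setminus\mathcal A}f_j$.
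\end{lemma}

\begin{proof}
The event says that all the edges from $\mathcal A$ to $\gh_j$ are closed. On it, the conditional weight in $W=V\setminus\mathcal A$ is the weight \eqref{EqWeight} for $L|_W$ with the single source $f_j$, multiplied by
\[
\prod_{x\in W}e^{-b_xr_x},\qquad b_x=\sum_{i\ne j}f_i(x)+\sum_{a\in\mathcal A}C_{xa}r_a .
\]
We have $e^{-b_xr_x}=\E[e^{-T_xr_x^2/2}]$, where $T_x$ is the hitting time of $b_x$ by a Brownian motion. So the conditional law is a mixture of one-source models for the networks $L|_W+T$, with $T\ge0$ diagonal. In each of them the free components have symmetric signs, so the mean of $\psi_j$ is the mean of the field, namely $u_T=(L|_W+T)^{-1}f_j$. Extend $u_T$ by $0$. Then $Lu_T=f_j-Tu_T$ on $W$ and $Lu_T\le0$ on $\mathcal A$. It remains to average over $T$.
\end{proof}

We write $u_j=\bE[\psi_j\mid\mathcal F_{j,\emptyset}]$. For distinct $i,l,j$, the contact $\mm_{il}$ is $\mathcal F_{j,\emptyset}$-measurable. So $\psi_j$ may be replaced by $u_j$ in the definition of $M$.

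\begin{cor}
\label{CorBounds}
We have $|U_i|\le h$, $\cE(U_i)\le k^2H$ and $\|LU_i\|_1\le2\|f\|_1$. Moreover, for $i\ne l$,
\[
\|\bE\mm_{il}\|_1\le\|f_l\|_1,\qquad G\,\bE\mm_{il}\le h_l .
\]
\end{cor}

\begin{proof}
We know that $0\le u_j\le h_j$ and $Lu_j\le f_j$, whence $\cE(u_j)\le H$. Since the row sums of $L$ are non-negative, $\sum_xLu_j(x)\ge0$, whence $\|Lu_j\|_1\le2\|f_j\|_1$. This gives the bounds on $U_i$. Next,
\[\bE[\mm_{il}\mid\mathcal F_{l,\emptyset}]=\1_{A_i}(f_l-Lu_l)\le f_l-Lu_l.\]
Summing over $V$, or applying $G$, gives the bounds on $\mm_{il}$.
\end{proof}

Next we bound $M$ by two random walks that avoid each other.

\begin{lemma}
\label{LemWalks}
Suppose that $L(x,y)=d_x(\1_{x=y}-p(x,y))$, with $d>0$ and $p$ a sub-Markov kernel. Let $X$ be a chain with kernel $p$, independent of $(r,\omega)$, with law $P_x$ when started at $x$. Let $\tau$ be its hitting time of $A_i$, and set
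\[
\Psi_i=\1_{\tau<\infty}\sum_yp(X_\tau,y)\,G_{V\setminus X[0,\tau]}f(y).
\]
Then
\[
\sum_{z,y}p(z,y)M(z,y)\le2k^2\sum_i\sum_xf(x)\,(\bE\otimes E_x)[\Psi_i].
\]
\end{lemma}

\begin{proof}
Let $i,l,j$ be distinct. By Lemma \ref{LemExplore},
\[
\bE[\mm_{il}(z)\psi_j(y)]\le\bE[\mm_{il}(z)\,G_{V\setminus(A_l\cup\{z\})}f(y)].
\]
Expand $G_Wf(y)$ as a sum over the paths $\wp$ from $y$ that stay in $W$, with non-negative weights that do not depend on $W$. For a fixed path $\wp$ avoiding $z$, apply Lemma \ref{LemExplore} to the index $l$ and to $S=\wp$. This gives
\begin{align*}
\bE[\mm_{il}(z)\1_{A_l\cap\wp=\emptyset}]
&\le\bE\Big[\1_{z\in A_i}\Big(f(z)+\sum_{a\ne z}C_{za}\,G_{V\setminus(A_i\cup\wp)}f(a)\Big)\Big]\\
&=\sum_xf(x)\,(\bP\otimes P_x)\big(\tau<\infty,\ X_\tau=z,\ X[0,\tau]\cap\wp=\emptyset\big).
\end{align*}
Summing over $\wp$ produces $G_{V\setminus X[0,\tau]}f(y)$. We then multiply by $p(z,y)$ and sum over $z$, $y$ and the indices.
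\end{proof}

\section{Stability under changes of the network}
\label{SecStab}

The estimates of this section make no assumption on the geometry of the network. We state them for $\log Z$. Since $Z\le e^{H/2}$, they also bound differences of $Z$.

\begin{prop}
\label{PropStab}
(1) For two families of sources $\ff,\ff'$,
\[
|\log Z(L,\ff)-\log Z(L,\ff')|\le\max(\|Gf\|_\infty,\|Gf'\|_\infty)\sum_i\|f_i-f_i'\|_1 .
\]

(2) If the sources are supported in $W\subset V$, then
\[
|\log Z(L,\ff)-\log Z(L|_W,\ff)|\le(k+1)\,\langle f,(G-G_W)f\rangle .
\]

(3) Let $L'$ be another network on $V$. Suppose that for all $u$,
\begin{equation}
\label{EqForm}
\sum_{\{x,y\}\subset V\cup\{\partial\}}|C'_{xy}-C_{xy}|\,(u(x)-u(y))^2\le\delta\,\cE(u).
\end{equation}
Let $\ell=1+\log(1+2\max_zG(z,z))$. If $\delta\ell\le1/2$ and $\|f\|_1,\|h\|_\infty\le A$, then
\[
|\log Z(L',\ff)-\log Z(L,\ff)|\lesssim\delta\ell,
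\]
with a constant depending only on $k$ and $A$.
\end{prop}

\begin{proof}
(1) Interpolate linearly, and use Lemma \ref{LemVar} and $|U_i|\le h$.

(2) By Proposition \ref{PropEq},
\begin{equation}
\label{EqK}
K(x,y)=\sum_ih_i(x)U_i(y)+2\sum_{i,l,j\text{ distinct}}\ \sum_zG(x,z)\,\bE[\mm_{il}(z)u_j(y)].
\end{equation}
Corollary \ref{CorBounds} then gives $|K(x,x)|\le(2k+1)h(x)^2$. Along $L_t=L+t\1_{V\setminus W}$ we have $\dot H_t=-\sum_{x\notin W}h_t(x)^2$. So $|\frac d{dt}\log Z|\le-(k+1)\dot H_t$. We integrate over $t\in[0,\infty)$. In the limit the field vanishes outside $W$, and it is the GFF of $L|_W$ in $W$.

(3) Let $L_t=(1-t)L+tL'$. Then $\cE_t\ge\cE/2$. Hence $H_t\le2A^2$, $G_t(z,z)\le2G(z,z)$, and the left side of \eqref{EqForm} is at most $2\delta\cE_t(u)$. We claim that for $z\in V$, $g=G_t(\cdot,z)$, and every $u\ge0$ with $L_tu\le f$,
\begin{equation}
\label{EqKey}
|\langle g,\dot Lu\rangle|\lesssim\delta\ell\,(A+\|h_t\|_\infty).
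\end{equation}

Note that $u\le h_t$. Put $w=\sqrt{1+g}$, and let $\nabla$ denote the difference along an edge $\{x,y\}$. Then
\[
\nabla g\,\nabla u=\nabla w\,\big(2\nabla(wu)-(u(x)+u(y))\nabla w\big).
\]
By \eqref{EqForm} and the Cauchy-Schwarz inequality,
\[
|\langle g,\dot Lu\rangle|\le4\delta\,\cE_t(w-1)^{1/2}\Big(\cE_t(wu)^{1/2}+\|u\|_\infty\,\cE_t(w-1)^{1/2}\Big).
\]
The inequality $(\sqrt a-\sqrt b)^2\le\frac14(a-b)(\log a-\log b)$ gives
\[\cE_t(w-1)\le\tfrac14\langle L_tg,\log(1+g)\rangle\le\ell/4.\]
Also,
\[
\cE_t(wu)=\langle L_tu,w^2u\rangle+\sum_{\{x,y\}}C^t_{xy}u(x)u(y)(\nabla w)^2\le2A^2+(1+\ell)\|h_t\|_\infty^2,
\]
because $\langle L_tu,w^2u\rangle\le\langle f,(1+g)h_t\rangle\le H_t+\|h_t\|_\infty h_t(z)$. This proves \eqref{EqKey}.

Take first $u=h_t$. Since $\dot h_t(z)=-\langle g,\dot Lh_t\rangle$, Gr\"onwall's lemma gives $\|h_t\|_\infty\lesssim A$ on $[0,1]$. Now insert \eqref{EqK} in $\Tr(\dot LK)$. The terms $\langle h_i,\dot LU_i\rangle$ are $O(\delta)$, by \eqref{EqForm} and Corollary \ref{CorBounds}. For the other terms use \eqref{EqKey} with $u=u_j$, together with $\|\bE\mm_{il}\|_1\le A$. We get $|\Tr(\dot LK)|\lesssim\delta\ell$, and Lemma \ref{LemVar} concludes.
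\end{proof}

\section{Spreading out the lattice}
\label{SecSpread}

From now on $\eps$ is small, and
\[
\theta=\frac1{200},\qquad s=\eps^{1-\theta},\qquad\Lambda=\{x\in\eps\Z^3:|x|\le\eps^{-1}\}.
\]
Let $L_\Lambda$ be the restriction to $\Lambda$ of the lattice operator, with form $\cE_\Lambda$ and inverse $G_\Lambda$.

A \emph{pendant structure} consists of a finite set $I$, a surjection $\pi:I\to\Lambda$, and positive weights $(c_a)_{a\in I}$. We write $\pi_*f(x)=\sum_{\pi a=x}f(a)$ and $\kappa=\pi_*c$. Attach each pendant $a$ to the site $\pi a$ by the conductance $c_a/t$, and eliminate the sites. This gives a network $L_t$ on $I$, with
\begin{equation}
\label{EqSchur}
\cE_t(u)=\min_{v}\Big(\cE_\Lambda(v)+t^{-1}\sum_ac_a(u(a)-v(\pi a))^2\Big).
\end{equation}
Its conductances and its Green function are
\begin{equation}
\label{EqPendant}
C^t_{ab}=t^{-2}c_ac_b\,(L_\Lambda+\kappa/t)^{-1}(\pi a,\pi b),\qquad
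G_t(a,b)=G_\Lambda(\pi a,\pi b)+\frac t{c_a}\1_{a=b}.
\end{equation}

Here is the associated chain. Let $Y$ be the walk on $\eps\Z^3$ that jumps at rate $\eps$ along each edge and is killed on leaving $\Lambda$. While $Y$ is at $\pi a$, the pendant $a$ rings at rate $c_a/t$. Start $Y$ at $\pi X_0$, and let $X_1,X_2,\dots$ be the successive pendants that ring. If $p_t$ is the kernel of $X$, then $L_t(a,b)=t^{-1}c_a(\1_{a=b}-p_t(a,b))$.

\begin{prop}
\label{PropSpread}
There is an absolute constant $\alpha_1>0$ with the following property. Suppose that each site has at most $A\eps^{-3\theta}$ pendants, that $c_a\ge\eps^{1+5\theta}/A$ for all $a$, and that the sources on $I$ satisfy
\[
\|f\|_1\le A,\qquad\pi_*f\le A\eps^3,\qquad f(a)\le As^2c_a .
\]
Then $|Z(L_1,\ff)-Z(L_\Lambda,\pi_*\ff)|\lesssim\eps^{\alpha_1}$, with a constant depending only on $k$ and $A$.
\end{prop}

We first show that a thinned random walk path is hard to avoid. Set
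\[
q=\eps^{6\theta},\qquad\rho=\eps^{-1/10},\qquad n_0=\lceil\eps^{-1/4}\rceil .
\]

\begin{lemma}
\label{LemHit}
Let $S,S'$ be simple random walks on $\Z^3$ started at $0$, and let $\xi_n,\xi'_n$ be Bernoulli variables of mean $q$, all independent. Let $\mathcal R=\{S_n:1\le n\le n_0,\ \xi_n=1\}$. Let $\mathrm{Esc}$ be the conditional probability, given $(S,\xi)$, that no time $n$ before $S'$ leaves the ball of radius $\rho$ satisfies both $\xi'_n=1$ and $S'_n\in\mathcal R$. There is $\alpha_0>0$ such that, for $\eps$ small,
\[
\mathbb P(\mathrm{Esc}>\eps^{\alpha_0})\le\eps^6 .
\]
\end{lemma}

\begin{proof}
Let $R_m=20^m\eps^{-13\theta}$, and let $m_*\asymp\log(1/\eps)$ be the largest index with $R_{m_*}\le\rho$. Let $T_m$ be the first time that $|S|\ge R_m$. Fix a small $\delta>0$. For $m<m_*$, write $R=R_m$ and $N=\lfloor\delta R^2\rfloor$, and set
\[
\nu=\sum_{n=T_m+1}^{T_m+N}\xi_n\delta_{S_n},\qquad
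\mathcal I=q^2\sum_{z,z'}\frac{\nu(z)\nu(z')}{1+|z-z'|}+q\sum_z\nu(z)^2 .
\]
We have $\E[(1+|S_n|)^{-1}]\lesssim n^{-1/2}$ and $\mathbb P(S_n=0)\lesssim n^{-3/2}$. Since $q^2\sqrt N\ge1$, it follows that
\[\E\mathcal I\lesssim q^4N^{3/2}+q^2N\lesssim q^4N^{3/2}.\]

Call $m$ \emph{good} if these $N$ steps stay within distance $R/2$ of $S_{T_m}$, the mass $|\nu|$ is at least $qN/2$, and $\mathcal I\le\delta^{-1}q^4N^{3/2}$. This event is decided by time $T_{m+1}$. Given the past at time $T_m$, it fails with probability $O(\delta)$, by the inequalities of Doob, Chebyshev and Markov. So at least half of the indices are good, except on an event of probability $2^{m_*}O(\delta)^{m_*/2}$. We fix $\delta$ so that this is at most $\eps^7$. Also, $T_{m_*}\le n_0$ except on an event of probability $O(\eps^7)$, since $n_0/\rho^2\ge\eps^{-1/20}$.

Fix $(S,\xi)$ outside these two events. Let $T'_m$ be the first time that $|S'|\ge R_m/5$. For a good $m$, put
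\[J=\sum_{T'_m\le n<T'_{m+1}}\xi'_n\,\nu(S'_n).\]
The support of $\nu$ lies in $\{R/2\le|z|\le2R\}$. There, the Green function of the ball of radius $4R$ from $S'_{T'_m}$ is of order $1/R$. Given the past of $S'$ at time $T'_m$, we therefore have $\E J\gtrsim q|\nu|/R$ and $\E J^2\lesssim\mathcal I/R$. Hence
\[
\mathbb P(J>0)\gtrsim\frac{q^2|\nu|^2}{R\,\mathcal I}\gtrsim\delta^{3/2}.
\]
Applying this successively to the good indices bounds $\mathrm{Esc}$ by a fixed positive power of $\eps$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PropSpread}]
The assumptions give $\|G_\Lambda\pi_*f\|_\infty\lesssim1$. So $\|h_t\|_\infty$ and $H_t$ are bounded for $t\in(0,1]$. We also have $G_t(a,a)\ge(6\eps)^{-1}$.

As $t\to0$, the field at $a$ converges to the lattice field at $\pi a$. By \eqref{EqPendant}, the conductance between two pendants of the same site tends to infinity. The total conductance between the pendants of two different sites tends to the lattice conductance. Hence $Z(L_t,\ff)\to Z(L_\Lambda,\pi_*\ff)$.

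By \eqref{EqPendant}, $\dot L_t=-L_t\,c^{-1}L_t$. Lemma \ref{LemVar}, Proposition \ref{PropEq} and $M(a,a)=0$ give
\[
\frac d{dt}\log Z=\frac12\sum_i\langle f_i/c,L_tU_i\rangle-\frac1{2t}\sum_{a,b}p_t(a,b)M(a,b).
\]
The first term is $O(s^2)$ by Corollary \ref{CorBounds}. By Lemma \ref{LemWalks},
\begin{equation}
\label{EqDer}
\Big|\frac{dZ}{dt}\Big|\lesssim s^2+\frac1t\max_{i,a}Z\,(\bE\otimes E_a)[\Psi_i].
\end{equation}
Note that $\Psi_i\le\|h_t\|_\infty\lesssim1$. We give two further bounds.

The first one is crude. For $z\in I$,
\[(G_t)_{I\setminus\{z\}}f=h_t-h_t(z)\,G_t(\cdot,z)/G_t(z,z).\]
Applying $L_t$ at $z$, we obtain
\[
\frac{c_z}t\sum_bp_t(z,b)\,(G_t)_{I\setminus\{z\}}f(b)\le\frac{h_t(z)}{G_t(z,z)}\lesssim\eps .
\]
With $z=X_\tau$ this gives
\begin{equation}
\label{EqCrude}
\Psi_i\lesssim t\,\eps^{-5\theta}.
\end{equation}

For the second bound, let $(\eps S_n)_n$ be the successive sites visited by $Y$. Choose one pendant $o(x)$ at each site $x$. Since $t\le1$, this pendant rings during a visit to $x$ with probability at least $c_{o(x)}/(6\eps+c_{o(x)})\ge q$. So we can construct independent Bernoulli variables $\xi_n$ of mean $q$, independent of $S$, such that $o(\eps S_n)$ rings during the $n$-th visit whenever $\xi_n=1$. We continue $S$ and $\xi$ after the killing time.

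Let $N$ be the index of the visit during which $X$ hits $A_i$. The first $n_0$ sites carry $O(n_0\eps^{-3\theta})$ pendants. So \eqref{EqOnePoint} gives
\begin{equation}
\label{EqEarly}
Z\,(\bP\otimes P_a)(N<n_0)\lesssim n_0\,\eps^{-3\theta}\eps^{1/2}\lesssim\eps^{1/5}.
\end{equation}

For each deterministic $n\ge n_0$, the reversed sequence $(S_{n-m}-S_n,\xi_{n-m})_{1\le m\le n_0}$ has the law considered in Lemma \ref{LemHit}. Denote its escape probability by $\mathrm{Esc}_n$. The mean number of steps of $Y$ in $\Lambda$ is $O(\eps^{-4})$, so this number exceeds $\eps^{-5}$ with probability $O(\eps)$. By a union bound, outside an event of probability $O(\eps)$, we have $\mathrm{Esc}_n\le\eps^{\alpha_0}$ for all $n\ge n_0$ before the killing time. This event does not involve $A_i$.

Suppose that we are outside this event and that $N\ge n_0$. Let $Y'$ be an independent copy of $Y$ started at $\eps S_N$. Let $\zeta$ be the first time that $Y'$ is killed or rings a pendant in $X[0,\tau]$. A ring of $b$ contributes $tf(b)/c_b$ to the path expansion of $\Psi_i$, and it occurs at rate $c_b/t$. Hence
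\[
\Psi_i\le E\int_0^\zeta\pi_*f(Y'_u)\,du .
\]
The time spent before $Y'$ moves to distance $\eps\rho$ contributes $O(\eps^2\rho^2)$. The set $X[0,\tau]$ contains $o(\eps S_n)$ for every $n<N$ with $\xi_n=1$. So $Y'$ reaches that distance before time $\zeta$ with probability at most $\mathrm{Esc}_N$. It follows that
\[\Psi_i\lesssim\eps^2\rho^2+\eps^{\alpha_0}\|G_\Lambda\pi_*f\|_\infty.\]
Together with \eqref{EqEarly}, this shows that
\begin{equation}
\label{EqFine}
Z\,(\bE\otimes E_a)[\Psi_i]\lesssim\eps^{\min(\alpha_0,1/5)}.
\end{equation}
We conclude by integrating \eqref{EqDer}, using \eqref{EqCrude} for $t\le\eps$ and \eqref{EqFine} for $\eps\le t\le1$.
\end{proof}

\section{Comparison of two lattices}
\label{SecCompare}

Let $\bF=(F_1,\dots,F_k)$ be non-negative Lipschitz functions with compact support in $\R^3$. Set
\[
Z_\eps(\bF)=\E\prod_\cC\Theta\big(\mu_\cC(F_1),\dots,\mu_\cC(F_k)\big),
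\]
where the product runs over the clusters of $\eps\Z^3$.

\begin{prop}
\label{PropCompare}
There is an absolute constant $\alpha>0$ such that the following hold.

(1) If $\Gamma$ is a similarity with ratio in $[1/2,2]$, then $|Z_\eps(\bF^\Gamma)-Z_\eps(\bF)|\lesssim\eps^\alpha$. The constant depends only on $\bF$ and on a bound for $|\Gamma(0)|$.

(2) If $\Gamma(x)=x/|x|^2$ and the supports of the $F_i$ avoid $0$, then $Z_\eps(\bF^\Gamma)-Z_\eps(\bF)\to0$.

(3) There is a limit $Z_0(\bF)$, and $|Z_\eps(\bF)-Z_0(\bF)|\lesssim\eps^\alpha$.
\end{prop}

\begin{proof}
If $\Gamma(x)=bx$, then $Z_\eps(\bF^\Gamma)=Z_{\eps/b}(\bF)$. So (3) follows from (1) by summing over dyadic scales. We prove (1) and (2) together.

In case (1), let $R=(100\eps)^{-1}$, $D=\{|x|<R\}$ and $D^+=\{|x|<2R\}$. In case (2), fix a large $R$, and let $D=\{1/R<|x|<R\}$ and $D^+=\{1/(2R)<|x|<2R\}$. In case (2) the constants may depend on $R$ unless we say otherwise. We will carry out a construction for $\Gamma$, and also for the identity map with the same $D$ and $D^+$.

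\smallskip
\emph{Step 1: two networks on the same vertex set.}
Let $\mathcal J=\eps^{1+\theta}\Z^3$, $v_0=\eps^{3+3\theta}$ and $c_0=v_0/s^2$. We define a pendant structure on $\Lambda$. The pendants of a site $y\in\Gamma(D^+)$ are the points $a\in\mathcal J$ with $\Gamma(a)\in y+[-\eps/2,\eps/2)^3$, and their weights are $c_a=|\Gamma'(a)|c_0$. Every other site has a single pendant, of weight $\eps^3/s^2$. Let $L^\Gamma$ be the corresponding network for $t=1$.

The preimage of a cube has volume $\eps^3|\Gamma'|^{-3}(1+O(\eps))$ and boundary area $O(\eps^2)$. Counting its points in $\mathcal J$, we get for the pendants $a$ of the first kind
\begin{equation}
\label{EqKappa}
\kappa(\pi a)=\eps^3\,(s|\Gamma'(a)|)^{-2}\,(1+O(\eps^\theta)).
\end{equation}

If $\Gamma$ is a similarity, let $\lambda_a$ be the constant $|\Gamma'|^{-1/2}$. If $\Gamma$ is the inversion, let $\lambda_a=4\pi G^\eps(0,\pi a)$. In both cases $\lambda_a=|\Gamma'(a)|^{-1/2}(1+O(\eps))$ for the pendants of the first kind. Moreover $\lambda$ comes from a superharmonic function on the lattice, so $L^\Gamma\lambda\ge0$. Therefore
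\[
\widetilde L^\Gamma=(\lambda L^\Gamma\lambda)|_{\mathcal J\cap D}
\]
is a network on $\mathcal J\cap D$.

Take the sources $f_i(a)=v_0F_i(a)/\lambda_a$ on $\mathcal J\cap D$, and $0$ on the other pendants. The same count gives $\pi_*f_i=\eps^3F_i^\Gamma+O(\eps^{3+\theta})$, with an error supported in a fixed bounded set. The assumptions of Proposition \ref{PropSpread} hold. We now pass from $Z_\eps(\bF^\Gamma)$ to $Z(\widetilde L^\Gamma,v_0\bF)$.
\begin{itemize}
\item Restricting the lattice to $\Lambda$ costs $O(\eps)$. This is Proposition \ref{PropStab} (2), applied in boxes that increase to $\eps\Z^3$. The passage to the limit is allowed because the clusters are finite.
\item Replacing $\eps^3\bF^\Gamma$ by $\pi_*\ff$ costs $O(\eps^\theta)$, by Proposition \ref{PropStab} (1).
\item Replacing $L_\Lambda$ by $L^\Gamma$ costs $O(\eps^{\alpha_1})$, by Proposition \ref{PropSpread}.
\item Restricting $L^\Gamma$ to $\mathcal J\cap D$ costs $O(1/R)$, with a constant independent of $R$ once $\eps$ is small. Indeed, the bound in Proposition \ref{PropStab} (2) is a multiple of $\sum_af(a)E_a[h(X_T)]$, where $T$ is the exit time of the chain from $\mathcal J\cap D$. If $|\pi X_T|\ge R/4$, then $h(X_T)=O(1/R)$. Otherwise we are in case (2) and the walk has entered the ball of radius $2/R$, which has probability $O(1/R)$.
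\item Conjugating by $\lambda$ costs nothing, by \eqref{EqGauge}.
\end{itemize}
The same holds for the identity map. So it is enough to show that
\begin{equation}
\label{EqGoal}
|Z(\widetilde L^\Gamma,v_0\bF)-Z(\widetilde L^{\mathrm{id}},v_0\bF)|\lesssim\eps^{\theta/2}.
\end{equation}
In case (2) we then let $\eps\to0$, and afterwards $R\to\infty$.

\smallskip
\emph{Step 2: the conductances.}
Let $G^\eps_m$ be the Green function of $\eps\Z^3$ with killing $\eps^3m^2$ at each site. Uniformly in $m\ge0$ and $y\ne0$,
\begin{equation}
\label{EqYukawa}
\Big|G^\eps_m(0,y)-\frac{e^{-m|y|}}{4\pi|y|}\Big|\lesssim\frac\eps{|y|^2}.
\end{equation}
To see this, work in lattice units, with $x=y/\eps$. Both terms are Laplace transforms in time of heat kernels. At times $u\ge|x|^{4/3}$ the two kernels differ by $O(u^{-5/2})$, by the local limit theorem. At earlier times both are smaller than any power of $1/|x|$. The integrated error is $O(|x|^{-2})$, which is \eqref{EqYukawa}.

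Put $\bar s=s\log^2(1/\eps)$, and call a quantity \emph{negligible} if it is $O(\eps^n)$ for every $n$. Let $a\in\mathcal J\cap D$. By \eqref{EqKappa}, each displacement of size $s$ of the walk near $\pi a$ produces a ring with probability bounded below. So the probability of moving a distance of order $\bar s$ before the first ring is negligible. This has three consequences.

First, the total conductance from $a$ to pendants other than the points $b\in\mathcal J$ with $|a-b|\le\bar s$ is negligible. This remains true after multiplication by $\lambda_a\lambda_b$, as $\max\lambda\lesssim\eps^{-1}$.

Second, $(L^\Gamma\lambda)(a)$ is negligible, since $\lambda$ is harmonic for the walk away from the origin and from the boundary of $\Lambda$.

Third, let $|a-b|\le\bar s$. Up to a negligible error, $(L_\Lambda+\kappa)^{-1}(\pi a,\pi b)$ depends only on $\kappa$ within distance $O(\bar s)$ of $\pi a$. By \eqref{EqKappa} and monotonicity in $\kappa$, it lies between two values $G^\eps_{m}(\pi a,\pi b)$ with $m=(s|\Gamma'(a)|)^{-1}(1+O(\eps^\theta))$, up to such an error. Also
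\[|\pi a-\pi b|=|\Gamma'(a)|\,|a-b|\,(1+O(\bar s))+O(\eps).\]

We insert this in \eqref{EqPendant} and use \eqref{EqYukawa}. For $|a-b|\lesssim\eps$ we use instead $G^\eps_m\lesssim\eps^{-1}$. The factors $|\Gamma'(a)|$ cancel, and we find for $|a-b|\le\bar s$
\begin{equation}
\label{EqCond}
\Big|\lambda_a\lambda_bC^\Gamma_{ab}-c_0^2\frac{e^{-|a-b|/s}}{4\pi(|a-b|+\eps)}\Big|\lesssim c_0^2\,\beta(a-b),
\qquad
\beta(x)=\frac{\eps^\theta}{|x|+\eps}+\frac\eps{(|x|+\eps)^2}.
\end{equation}
The main term does not depend on $\Gamma$.

\smallskip
\emph{Step 3: the quadratic forms.}
We check \eqref{EqForm} for $L=\widetilde L^{\mathrm{id}}$ and $L'=\widetilde L^\Gamma$. Let $u$ be a function on $\mathcal J\cap D$, extended by $0$. The conductance from $a$ to the cemetery in $\widetilde L^\Gamma$ is
\[\lambda_a(L^\Gamma\lambda)(a)+\sum_{b\notin\mathcal J\cap D}\lambda_a\lambda_bC^\Gamma_{ab}.\]
So by Step 2, the left side of \eqref{EqForm} is bounded by a multiple of
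\begin{equation}
\label{EqSum}
c_0^2\sum_{a\in\mathcal J\cap D}\ \sum_{b\in\mathcal J,\,|a-b|\le\bar s}\beta(a-b)(u(a)-u(b))^2,
\end{equation}
plus a negligible multiple of $\sum_au(a)^2$. The latter sum is at most $\Tr(L^{-1})\,\cE(u)$, and the trace is polynomial in $1/\eps$.

Let $v$ be the minimizer in \eqref{EqSchur} for the identity structure and $t=1$, extended by $0$. Split $u(a)-u(b)$ into $u(a)-v(\pi a)$, $v(\pi a)-v(\pi b)$ and $v(\pi b)-u(b)$. Put
\[
B=s^{-2}\int_{|x|\le2\bar s}\beta(x)\,dx\lesssim s^{-2}(\eps^\theta\bar s^2+\eps\bar s)\lesssim\eps^\theta\log^4(1/\eps).
\]
We have $c_0\sum_{|a-b|\le\bar s}\beta(a-b)\lesssim B$ for each $a$. So the first and third pieces contribute $O(B)\,\cE(u)$ to \eqref{EqSum}. For the middle piece, note that for $e\in\eps\Z^3$,
\[\sum_y(v(y+e)-v(y))^2\lesssim|e|^2\eps^{-3}\cE_\Lambda(v).\]
Its contribution is therefore at most a multiple of
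\[
\eps^6s^{-4}\sum_{e\in\eps\Z^3,\,|e|\le2\bar s}\beta(e)\,\bar s^2\eps^{-3}\cE_\Lambda(v)\lesssim B\,(\bar s/s)^2\,\cE(u).
\]
Thus \eqref{EqForm} holds with $\delta\lesssim\eps^\theta\log^8(1/\eps)$. By \eqref{EqPendant}, $\ell\lesssim\log(1/\eps)$. Proposition \ref{PropStab} (3) now gives \eqref{EqGoal}.
\end{proof}

\section{Convergence of the clusters}
\label{SecLimit}

The signs of the clusters are independent and uniform. Hence
\begin{equation}
\label{EqTwo}
\E[|\phi_x\phi_y|\1_{x,y\text{ in the same cluster}}]=G^\eps(x,y).
\end{equation}
For the same reason, the $n$-th moment of $\Sigma^\eps=\sum_\cC\mu_\cC(\chi)^2$ is at most the $2n$-th moment of the Gaussian variable $\eps^3\sum_x\chi(x)\phi_x$. The variance of this variable is bounded, so
\begin{equation}
\label{EqExp}
\sup_{\eps\le1}\E[(\Sigma^\eps)^n]\le B^nn!
\end{equation}
for some constant $B$. We first show that clusters of small mass can be ignored.

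\begin{lemma}
\label{LemDust}
Let $g\in C_c(\R^3)$ be non-negative. Then
\[
\E\sum_\cC\mu_\cC(g)\1_{\diam\cC\ge\rho}\lesssim\rho^{-1/2},\qquad
\lim_{\delta\to0}\limsup_{\eps\to0}\E\sum_\cC\mu_\cC(g)^2\1_{\mu_\cC(g)\le\delta}=0 .
\]
\end{lemma}

\begin{proof}
Let $P(a)$ be the conditional probability, given $\sqrt\eps\,|\phi_0|=a$, that the cluster of $0$ leaves the ball of radius $\rho/2$. We use the Ray-Knight coupling on a finite metric graph \cite{Lup16,ALS20}. It describes this cluster as the union of a Poisson process of excursions from $0$, with intensity proportional to $a^2$, and of the sign clusters that these excursions hit, for an independent GFF conditioned to vanish at $0$.

In a finite box we therefore have $P(a)=\E[1-e^{-a^2Q}]$ for a random variable $Q\ge0$. So $P$ is non-decreasing and concave in $a^2$. These two properties pass to the infinite volume limit. They give $P(a)\le(1+a^2)P(1)$, and with Theorem \ref{ThmArm} they give $P(1)\lesssim(\eps/\rho)^{1/2}$. Hence
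\[\E[|\phi_0|\1_{\diam\cC\ge\rho}]\lesssim\rho^{-1/2}\]
for the cluster $\cC$ of $0$. This is the first claim.

For the second claim, split the clusters according to whether $\diam\cC\ge\rho$. By the first claim and \eqref{EqTwo}, the expectation is $O(\delta\rho^{-1/2}+\rho^2)$ for $\eps\le\rho$.
\end{proof}

Let $\cP$ be a partition of $\{1,\dots,n\}$ without singletons. For $g_1,\dots,g_n\in C_c(\R^3)$, set
\[
T^\eps_\cP(g_1,\dots,g_n)=\E\sum_{(\cC_P)_{P\in\cP}\text{ distinct}}\ \prod_{P\in\cP}\ \prod_{a\in P}\mu_{\cC_P}(g_a).
\]

\begin{lemma}
\label{LemMoments}
The quantity $T^\eps_\cP(g_1,\dots,g_n)$ has a limit $T_\cP(g_1,\dots,g_n)$. This limit is unchanged when every $g_a$ is replaced by $g_a^\Gamma$, where $\Gamma$ is a similarity. The same holds for the inversion if the supports avoid $0$.
\end{lemma}

\begin{proof}
By multilinearity and \eqref{EqExp}, we may assume that the $g_a$ are non-negative and Lipschitz. Let $\mathcal Q=\{Q_1,\dots,Q_k\}$ be any partition of $\{1,\dots,n\}$, and take $F_i=\sum_{a\in Q_i}t_ag_a$.

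The function $\Theta$ is entire, of exponential growth, and equals $1+O(|m|^2)$ near $0$. So $|\Theta(m)|\le\cosh(B\sum_i|m_i|)$ on $\mathbb C^k$ for some $B$. Therefore $Z_\eps(\bF)$ is an entire function of $t\in\mathbb C^n$, locally bounded uniformly in $\eps$. By Proposition \ref{PropCompare} it converges on $[0,\infty)^n$. By Montel's theorem its Taylor coefficients converge, and their limits have the stated invariance.

The coefficient of $t_1\cdots t_n$ is $\sum_\cP\vartheta_\cP(\mathcal Q)\,T^\eps_\cP$, where
\[
\vartheta_\cP(\mathcal Q)=\prod_{P\in\cP}\Big((-1)^{|P|}+\frac12\sum_{P'}2^{|P'|}(-1)^{|P|-|P'|}\Big).
\]
Here $P'$ runs over the non-empty subsets of $P$ that are contained in a block of $\mathcal Q$. A singleton $P$ would give the factor $0$, so only partitions $\cP$ without singletons appear.

Expand the product. Then $\vartheta_\cP$ is a linear combination of the functions $\mathcal Q\mapsto\1_{\cP'\text{ refines }\mathcal Q}$, where $\cP'$ runs over the refinements of $\cP$. The coefficient of $\cP'=\cP$ is $\prod_P2^{|P|-1}\ne0$. These indicator functions are linearly independent, and so by triangularity the $\vartheta_\cP$ are linearly independent too. Thus each $T^\eps_\cP$ is a fixed linear combination of the Taylor coefficients above.
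\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmConv}]
By \eqref{EqExp}, the mean number of clusters with $\mu_\cC(\chi)\ge\delta$ is $O(\delta^{-2})$. By \eqref{EqTwo}, $\E\sum_\cC\mu_\cC(\chi\1_{|x|>R})^2\to0$ as $R\to\infty$, uniformly in $\eps$. So the point processes $\bM^\eps$ are tight.

Let $\bM=(\mu_j)$ be a subsequential limit. It satisfies \eqref{EqExp}, by Fatou's lemma. The sum defining $T^\eps_\cP$ is bounded by a multiple of $(\Sigma^\eps)^{n/2}$, so it is uniformly integrable. Every block has at least two elements, so Lemma \ref{LemDust} allows us to discard the clusters of small mass. It follows that the corresponding moments of $\bM$ are the $T_\cP$.

These moments determine the law of $\bM$. Indeed, fix $g=(g_1,\dots,g_r)$ in $C_c(\R^3)$, and write $\mu_j(g)\in\R^r$ for the vector of integrals. For $p\ge1$, consider the finite measure on $(\R^r)^p$ given by
\[
\E\sum_{j_1,\dots,j_p\text{ distinct}}|\mu_{j_1}(g)|^2\cdots|\mu_{j_p}(g)|^2\ \delta_{(\mu_{j_1}(g),\dots,\mu_{j_p}(g))} .
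\]
Its moments are sums of $T_\cP$'s. It has exponential moments by \eqref{EqExp}, so it is determined by them. These measures determine all the moments of $\sum_j\Upsilon(\mu_j(g))$, for $\Upsilon$ bounded, continuous and zero near the origin of $\R^r$. That sum also has exponential moments, so its law is determined. Since $g$ and $\Upsilon$ are arbitrary, the law of $\bM$ is determined. This proves the convergence.

By \eqref{EqTwo} and the convergence of the moments,
\[\E\sum_j\mu_j\otimes\mu_j=(4\pi|x-y|)^{-1}dx\,dy.\]
This measure does not charge the diagonal, so the $\mu_j$ have no atoms. The first bound of Lemma \ref{LemDust} and lower semicontinuity give
\[\E\sum_j\mu_j(g)\1_{\mu_j(\{|x|>\rho\})>0}\to0\qquad\text{as }\rho\to\infty,\]
for every non-negative $g\in C_c(\R^3)$. So the supports are compact.

Finally, $\sum_j\sigma_j\mu_j(g)$ converges in $L^2$ because $\E\sum_j\mu_j(g)^2<\infty$. By Lemma \ref{LemDust} applied to $|g|$, its characteristic function is
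\[
\E\prod_j\cos\mu_j(g)=\lim_{\eps\to0}\E\prod_\cC\cos\mu_\cC(g)
=\exp\Big(-\frac12\iint\frac{g(x)g(y)}{4\pi|x-y|}\,dx\,dy\Big).
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmInv}]
Let $\Gamma$ be a similarity or the inversion. By Lemma \ref{LemMoments}, the collections $(\mu_j^\Gamma)$ and $(\mu_j)$ have the same moments $T_\cP$ for test functions supported in $\R^3\setminus\{0\}$. The argument of the previous proof shows that their restrictions to $\R^3\setminus\{0\}$ have the same law. Since the measures have no atoms, these restrictions determine them. The similarities and the inversion generate the M\"obius group.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorThree}]
By Lemma \ref{LemMoments}, the limit is the integral of $g$ against the Radon measure $\mathcal T=\E\sum_j\mu_j^{\otimes3}$. This measure is non-zero, because the $\mu_j$ add up with signs to a GFF. It is carried by the triples of distinct points, because the $\mu_j$ have no atoms.

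We have $|\Gamma x-\Gamma y|^2=|\Gamma'(x)|\,|\Gamma'(y)|\,|x-y|^2$. Together with Theorem \ref{ThmInv}, this shows that
\[(|x-y|\,|y-z|\,|z-x|)^{-5/2}\,\mathcal T\]
is M\"obius invariant. So is $(|x-y|\,|y-z|\,|z-x|)^{-3}dx\,dy\,dz$. The M\"obius group acts transitively on the triples of distinct points, so these two measures are proportional.
\end{proof}

\end{document}
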